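\documentclass[a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Es}{{\rm Es}}
\newcommand{\Esc}{{\rm Esc}}
\newcommand{\LE}{{\rm LE}}
\newcommand{\cp}{{\rm cap}}
\newcommand{\eps}{\varepsilon}
\newcommand{\oB}{\overline{B}}
\newcommand{\ev}[1]{\langle #1\rangle}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\se}{\mathsf{e}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title{\bf\large Strict exponent bounds and uniform one-point estimates\\ for loop-erased random walk in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

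\begin{abstract}
Loop-erased random walk in $\Z^3$ visits a point at distance $m$ with probability of order $m^{-1-\alpha}$, where $\alpha$ is known to lie in $[1/3,1/2]$. We exclude both endpoints, so that the growth exponent $\beta=2-\alpha$ satisfies $3/2<\beta<5/3$. We also show that the sharp asymptotics of the one-point function in a ball hold down to the lattice scale: the relative error is a negative power of the distance, in lattice units, from the point to the center and the boundary.
\end{abstract}

\section{Introduction}
\subsection{Background and main results}
Removing the loops of a simple random walk in the order in which they appear produces Lawler's loop-erased random walk (LERW) \cite{Law80}, which is also the law of a branch of the uniform spanning tree \cite{Wil}. Our subject is its one-point function, the probability of visiting a given vertex. In two dimensions this function decays with exponent $3/4$ \cite{Ken}, and sharp asymptotics are known \cite{BLV}. In three dimensions the scaling limit exists \cite{Koz} and has recently been characterized \cite{CLS}, but the exponent is unknown.

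Let $\gamma_m$ be the loop-erasure of simple random walk on $\Z^3$, started at $0$ and stopped on leaving $B(m)=\{x:|x|<m\}$. Shiraishi \cite{S} proved the existence of an exponent $\alpha$ for which the expected length of $\gamma_m$ is $m^{2-\alpha+o(1)}$. Li and Shiraishi \cite[Theorem 1.1]{LS} then showed that there are constants $c,\delta>0$ and a function $g$ on the punctured unit ball, locally bounded away from $0$ and $\infty$, such that for dyadic $m$ and $x\in B(m)\setminus\{0\}$,
\begin{equation}\label{old}
P(x\in\gamma_m)=g(x/m)\,m^{-1-\alpha}\Big\{1+O\big((m/d)^{c}\,m^{-\delta}\big)\Big\},\qquad d=\min\{|x|,\,m-|x|\}.
\end{equation}
Hern\'andez-Torres, Li and Shiraishi \cite[Theorem 1.3 and Corollary 1.5]{HLS} extended \eqref{old} to all integers $m$, and proved that for some $b_1,b_2>0$,
\begin{equation}\label{gasym}
g(\xi)=b_1|\xi|^{-1-\alpha}\{1+O(|\xi|^\delta)\},\qquad g(\xi)=b_2(1-|\xi|)^{1-\alpha}\{1+O((1-|\xi|)^\delta)\}
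\end{equation}
as $|\xi|\to0$ and $|\xi|\to1$, respectively. The error in \eqref{old} is small only when $d\gg m^{1-\delta/c}$.

For the exponent, Lawler's bounds \cite{Law99} give $1/3\le\alpha<1$. The upper bound was lowered in 2026, first to $0.9999$ by Liu \cite{Liu} and then to $1/2$ by Cai \cite[Theorem 1.3]{Cai}. The best range that we know of is therefore $\alpha\in[1/3,1/2]$, as recorded in \cite{CLSX}. Simulations give $\alpha\approx0.376$ \cite{Wil2}.

Our main theorem improves both the range of the exponent and the error term.

\begin{thm}\label{MAIN}
The exponent in \eqref{old} satisfies
\[
\frac13<\alpha<\frac12 .
\]
Moreover, there is $\delta>0$ such that for all integers $m$ and all $x\in B(m)$ with $d=\min\{|x|,m-|x|\}\ge1$,
\begin{equation}\label{new}
P(x\in\gamma_m)=g(x/m)\,m^{-1-\alpha}\big\{1+O(d^{-\delta})\big\},
\end{equation}
with a universal implicit constant.
\end{thm}

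The proof gives no numerical value for the two gaps. The inequality $\alpha>1/3$ will be deduced from a statement about non-intersection probabilities. Let $\eta$ be the infinite LERW from $0$, and let $\eta_r$ be $\eta$ stopped on leaving $B(r)$. Let $S$ be an independent simple random walk from $0$, with exit time $T_r$ from $B(r)$, and put
\[
X_r=P\big(S[1,T_r]\cap\eta_r=\emptyset\ \big|\ \eta\big).
\]
The mean of $X_r$ is of order $r^{-\alpha}$, but its typical value is smaller.

\begin{thm}\label{QUENCHED}
As $r\to\infty$, $r^\alpha X_r\to0$ in probability.
\end{thm}

The number $\beta=2-\alpha$ is the Hausdorff dimension of the scaling limit \cite{S2}, and $6/(3+\beta)$ is the spectral dimension of the uniform spanning tree of $\Z^3$ \cite{ACHS}. Hence we obtain the following.

\begin{cor}
The dimension of three-dimensional LERW lies in $(3/2,5/3)$, and so differs from the Flory value $5/3$. The spectral dimension of the uniform spanning tree of $\Z^3$ lies in $(9/7,4/3)$, and so differs from the Alexander--Orbach value $4/3$.
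\end{cor}

\subsection{A few words on the proofs}
We begin with $\alpha>1/3$.
\begin{itemize}
\item Lawler's bound comes from H\"older's inequality and the fact that the third moment of the escape probability is $O(1/r)$. Since \eqref{old} has no logarithmic correction, $\alpha=1/3$ would make the normalized escape probability uniformly integrable. Theorem \ref{QUENCHED} rules this out.
\item To prove Theorem \ref{QUENCHED}, we show that at each scale LERW has a positive chance of forming a cage which a random walk is very unlikely to cross. Fluctuations across scales also underlie Lawler's proof of strict concavity for Brownian intersection exponents \cite{Law98}. The construction of the cage uses a symmetry argument of Lyons, Peres and Schramm \cite{LPS}.
\end{itemize}
For $\alpha<1/2$ we work with the wired spanning forest of $B(N)$.
\begin{itemize}
\item Two neighbors lie in different trees with probability of order $N^{-\alpha}$, and three nearby points do so with probability at least $c/N$ along a subsequence. We show that a certain quadratic form $K$ on symmetric matrices is nonnegative. The proof uses the Lieb--Sokal lemma \cite{LiSo}, in the spirit of the expected characteristic polynomials of \cite{MSS}.
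\item On diagonal matrices, $K\ge0$ already yields Cai's bound $\alpha\le1/2$. We have not seen the full text of \cite{Cai}, which also concerns a quadratic inequality for spanning trees. We claim no priority for any part of Proposition \ref{PSD} that it may contain.
\item Strictness comes from off-diagonal entries, which record the tree containing a distant point. Given two separate trees, this point lies in a prescribed one with probability about $1/2$. Given three, the probability is at most about $1/3$. We derive these symmetries from Fomin's identity \cite{Fom} and the cages. If $\alpha=1/2$, the mismatch produces one vector per scale. These vectors are almost orthogonal for $K$, yet all are correlated with one fixed vector, which is impossible.
\end{itemize}
Finally, \eqref{new} is reduced to \eqref{old} by replacing $B(m)$ with a ball whose radius is slightly larger than $d$ on the logarithmic scale.

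Section \ref{sec:pre} collects notation and known facts. Section \ref{sec:low} proves Theorem \ref{QUENCHED} and $\alpha>1/3$, Section \ref{sec:up} proves $\alpha<1/2$, and Section \ref{sec:unif} proves \eqref{new}.

\section{Notation, conventions and basic facts on LERW}\label{sec:pre}
\subsection{Notation and conventions}
Let $B(x,r)=\{y\in\Z^3:|y-x|<r\}$. We write $\partial A$ for the outer boundary of $A$, and $\overline A=A\cup\partial A$. The exit times of a path from $B(r)$ and from $A$ are $T_r$ and $\tau_A$. Concatenation is denoted by $\oplus$, loop-erasure by $\LE$, and the average over a finite set by $\avg$. Constants $c,C$ are universal unless indicated, and may vary between lines.

Let $G_A$ be the Green's function of the walk killed on leaving $A$. For finite $V\subset A$, set
\[
\Esc_A(V,z)=P^z\big(S[1,\tau_A)\cap V=\emptyset\big),\qquad \cp_A(V)=\sum_{z\in V}\Esc_A(V,z).
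\]
The subscript is dropped when $A=\Z^3$. We use the standard estimates of \cite{LL} freely: Green's function bounds, Harnack and difference estimates, gambler's ruin, and the bound $Cr/|y|$ for hitting $B(r)$ from $y$. We also use the mean value inequality $\max_{\oB(r)}h\le C\avg_{B(3r)}h$, valid for $h\ge0$ subharmonic in $B(3r)$.

If $z\in V\subset\oB(x,r)$ and $r\ge4$, then
\begin{equation}\label{exit}
P^z\big(S\text{ leaves }B(x,2r)\text{ before returning to }V\big)\le C\,\Esc(V,z),
\end{equation}
because a walk from $\partial B(x,2r)$ never hits $\oB(x,r)$ with probability at least $c$.

\begin{lem}\label{CAP}
For distinct $v_1,\dots,v_n\in A$, we have $\sum_j\Esc_A(\{v_1,\dots,v_j\},v_j)^2\le\cp_A\{v_1,\dots,v_n\}$.
\end{lem}
\begin{proof}
Let $V'=V\cup\{v\}$ with $v\notin V$. The last exit decomposition and the symmetry of $G_A$ give $\cp_A(V)=\sum_{y\in V'}\Esc_A(V',y)P^y(S[0,\tau_A)\cap V\neq\emptyset)$. Therefore
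$\cp_A(V')-\cp_A(V)=\Esc_A(V',v)\Esc_A(V,v)\ge\Esc_A(V',v)^2$.
\end{proof}

\subsection{Path weights, reversibility and the domain Markov property}
For a self-avoiding path $\omega=[\omega_0,\dots,\omega_n]$ in $A$, let
\[
W_A(\omega)=6^{-n}\prod_{j=0}^nG_{A\setminus\omega[0,j-1]}(\omega_j,\omega_j).
\]
This is the total weight of the walks in $A$ with loop-erasure $\omega$. It increases with $A$ and is invariant under reversal of $\omega$. LERW in $A$ from $\omega_0$ begins with $\omega$ with probability $W_A(\omega)\Esc_A(\omega,\omega_n)$. Given this, it continues as the loop-erasure of a walk from $\omega_n$ conditioned not to return to $\omega$. See \cite[Chapters 9 and 11]{LL}.

For $\omega$ from $0$ to $x$, let $\hat\omega_r$ be its reversal, translated by $-x$ and stopped on leaving $B(r)$.

\begin{lem}\label{DOM}
Let $4\le r\le|x|/4$. The paths $\omega$ from $0$ to $x$ with $\hat\omega_r=\zeta$ have total $W$-weight at most $CP(\eta_r=\zeta)/|x|$. For $\rho\ge2|x|$, those among them which leave $B(\rho)$ have weight at most $CP(\eta_r=\zeta)/\rho$.
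\end{lem}
\begin{proof}
Let $z$ be the endpoint of $\zeta$. By reversal, the first weight equals $W(\zeta)$ times the expected number of visits to $0$ by a walk from $x+z$ before it returns to $x+\zeta$. By \eqref{exit} this number is at most $C\,\Esc(\zeta,z)/|x|$. For the second bound, count only the visits made after leaving $B(\rho)$.
\end{proof}

\subsection{Escape probabilities}
For $\gamma=\gamma_N$, let $\gamma^{(t)}$ be the part of $\gamma$ from its last visit to $\partial B(t)$ onwards. Let $S$ be an independent walk from $0$. We use four known results.
\begin{itemize}
\item[(F1)] \cite[Corollary 4.5]{Mas} If $N\ge4r$, the ratio $P(\gamma[0,T_r]=\zeta)/P(\eta_r=\zeta)$ lies in $[c,C]$ and equals $1+O(r/N)$.
\item[(F2)] \cite[Proposition 4.6]{Mas} If $4s\le t\le N$, the joint law of $\gamma[0,T_s]$ and $\gamma^{(t)}$ is at most $C$ times the product of the marginals.
\item[(F3)] \cite[Corollary 1.3]{LS} $P(S[1,T_N]\cap\gamma=\emptyset)\asymp N^{-\alpha}$ and $\Es(t,N):=P(S[1,T_N]\cap\gamma^{(t)}=\emptyset)\asymp(t/N)^\alpha$.
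\item[(F4)] \cite[Proposition 3.5]{LS} Let $N=2^n$, let $\mathcal G_k$ be generated by $\gamma[0,T_{2^k}]$ and $S[0,T_{2^k}]$, and let $A_k=\{\gamma[0,T_{2^k}]\cap S[1,T_{2^k}]=\emptyset\}$. For $0.9n<k\le n-30$,
\[P(A_n\,|\,\mathcal G_k)\asymp\Es(2^k,2^n)\,P(A_{k+1}\,|\,\mathcal G_k).\]
\end{itemize}
We write $X_r(\zeta)$ for the value of $X_r$ when $\eta$ is replaced by a path $\zeta$. Note that $X_r$ is nonincreasing in $r$.

\begin{lem}\label{MEAN}
There is $C$ such that $E[X_r]\le Cr^{-\alpha}$ for $r\ge1$, and such that for each fixed $i\ge0$ and all sufficiently large $k$,
\[E[X_{2^k}\,|\,\eta_{2^{k-i}}]\le C\,2^{-\alpha i}X_{2^{k-i}}.\]
\end{lem}
\begin{proof}
Take $n=k+29$ and $i\geq1$. By (F4) at level $k-1$, $P(A_k|\mathcal G_{k-1})\le CP(A_n|\mathcal G_{k-1})$. Hence $P(A_k)\le C2^{-\alpha k}$ by (F3), and $P(A_k|\mathcal G_{k-i})\le C2^{-\alpha i}1_{A_{k-i}}$ by (F4) at level $k-i$. Average over $S$ and pass from $\gamma$ to $\eta$ by (F1).
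\end{proof}

\section{Typical non-intersection probability and the bound $\alpha>1/3$}\label{sec:low}
We first derive both results from one proposition, whose proof is given in Section \ref{sec:cage}.

\subsection{Proof of Theorem \ref{QUENCHED} and of $\alpha>1/3$}
Say that $\eta$ has an \emph{$\eps$-cage at scale $r$} if
\[
P^v\big(S[0,T_{8r}]\cap\eta_{8r}=\emptyset\big)\le\eps\quad\text{for all }v\in\oB(r).
\]
On this event $X_{8r}\le\eps X_r$.

\begin{prop}\label{CAGE}
For every $\eps>0$ there is $p>0$ such that for all sufficiently large dyadic $r$,
$P(\eta\text{ has an $\eps$-cage at scale }r\,|\,\eta_r)\ge p$ almost surely.
\end{prop}

\begin{proof}[Proof of Theorem \ref{QUENCHED} assuming Proposition \ref{CAGE}]
By monotonicity it suffices to treat $Y_k=8^{\alpha k}X_{8^k}$. Fix $\theta\in(0,1)$, let $p$ correspond to $\eps=\theta^3/8$, and fix an integer $n\ge1/(p\theta)$. For large $k$, let $\sigma$ be the first $j\in[k-n,k]$ with $Y_j\le\theta^2$, and put $\sigma=\infty$ if there is none.

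On $\{\sigma>j,\ Y_j\le1/\theta\}$, a cage at scale $8^j$ forces $\sigma=j+1$. As $E[Y_j]\le C$,
\[
P(\sigma=j+1)\ge p\,\big(P(\sigma=\infty)-C\theta\big),\qquad k-n\le j<k.
\]
Summing over $j$ gives $P(\sigma=\infty)\le C\theta$. Lemma \ref{MEAN} gives $E[Y_k;\sigma<\infty]\le C\theta^2$. Thus $P(Y_k>\theta)\le C\theta$ for all large $k$, with $C$ independent of $\theta$.
\end{proof}

\begin{proof}[Proof that $\alpha>1/3$]
Let $m$ be large and dyadic, $B=B(m)$, $r=m/16$ and $H=\{x\in\Z^3:m/4\le|x|\le m/2\}$. Let $\nu$ give mass $W_B(\omega)$ to each self-avoiding path $\omega\subset B$ from $0$ to a point $x\in H$, and put $Z(\omega)=\Esc_B(\omega,x)$. Then $\nu(\omega)Z(\omega)$ is the probability that $\gamma_m$ begins with $\omega$. By \eqref{old} and Lemma \ref{CAP},
\begin{align*}
\int Z\,d\nu&=\sum_{x\in H}P(x\in\gamma_m)\ge c\,m^{2-\alpha},\\
\int Z^3\,d\nu&=E\sum_{j:\gamma_m(j)\in H}\Esc_B\big(\gamma_m[0,j],\gamma_m(j)\big)^2\le\cp_B(H)\le Cm.
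\end{align*}
Also $Z(\omega)\le X_r(\hat\omega_r)$, and $\nu(\hat\omega_r=\zeta)\le Cm^2P(\eta_r=\zeta)$ by Lemma \ref{DOM}. Split the first integral according to whether $X_r(\hat\omega_r)\le\theta r^{-\alpha}$, and apply H\"older's inequality to the remaining part:
\[
c\,m^{2-\alpha}\le C\theta\,m^{2-\alpha}+C\,m^{1/3}\big(m^2P(r^\alpha X_r>\theta)\big)^{2/3}.
\]
Fix $\theta$ so that the first term on the right is at most half of the left side. Theorem \ref{QUENCHED} then gives $m^{2-\alpha}=o(m^{5/3})$.
\end{proof}

\subsection{Proof of Proposition \ref{CAGE}}\label{sec:cage}
The cage is assembled from pieces of a smaller size $\ell$. Let $U$ be the set of lattice points within distance $\ell/10$ of the segment $[0,\ell e_1]$, and let $U^+=U\cap\{y_1\ge9\ell/10\}$. A walk \emph{succeeds} if it reaches $B(\ell e_1,\ell/20)$ before leaving $U$, and it is then stopped.

\begin{lem}\label{PIECE}
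Let $\ell$ be large, and let $\pi$ be any finite path which avoids $U^+$ and ends at $y\in B(\ell/20)$. With probability at least $c$, the walk $S$ from $y$ succeeds, and the part $\kappa$ of $\LE(\pi\oplus S)$ before its first visit to $U^+$ satisfies $\cp(\kappa\cap U)\ge c\ell$.
\end{lem}
\begin{proof}
We adapt the argument of \cite{LPS}. Let $S'$ be an independent walk from $-2\ell e_1$, and let $V=B(\ell e_1/2,\ell/20)$. Call $(n,n')$ a meeting if $S_n=S'_{n'}\in V$, if $S[0,n]\subset U\setminus U^+$, and if both continuations $S_{n+\cdot}$ and $S'_{n'+\cdot}$ succeed.

For a meeting let $\lambda=\LE(\pi\oplus S[0,n])$. Let $i$ and $i'$ be the smallest indices of vertices of $\lambda$ visited by the two stopped continuations. Call the meeting good if $i'\le i$. In that case $\lambda[0,i]$ is never erased and avoids $U^+$, so $S'$ hits $\kappa\cap U$ at $\lambda(i')$.

Let $\mathcal N$ count the good meetings. Given the pasts, the two continuations are exchangeable. So $E\mathcal N$ is at least half the expected number of meetings, which gives $E\mathcal N\ge c\ell^3\ell^{-2}=c\ell$. Bounding $\mathcal N$ by the number of all $(n,n')$ with $S_n=S'_{n'}\in V$ gives
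\[
E\mathcal N^2\le C\ell^{-2}\sum_{v,v'\in V}G(v,v')^2\le C\ell^2 .
\]
Hence $P(\mathcal N>0)\ge c$. Since $S'$ hits a set $F\subset U$ with probability at most $C\cp(F)/\ell$, we get $E[\cp(\kappa\cap U);S\text{ succeeds}]\ge c\ell$. The lemma follows because $\cp(U)\le C\ell$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{CAGE}]
Let $D$ be a large power of $2$, let $\ell=r/D$, and let $\Sigma$ be the set of lattice points on the surface of $[-3r,3r]^3$. Fix a self-avoiding nearest-neighbor path $v_0,\dots,v_n$ in $\ell\Z^3$, with $n=n(D)$, of the following form. It goes straight down from $(0,0,-2r)$ to $(0,0,-3r)$. It then winds within $\Sigma$, ring by ring, to $(0,0,3r)$, passing within $2\ell$ of every point of $\Sigma$. It ends with one step upwards. Let $U_i,U_i^+$ be the copies of $U,U^+$ along $[v_{i-1},v_i]$. Then
\begin{equation}\label{tubes}
U_i\cap U_j=\emptyset\ \ (|i-j|\ge2),\qquad U_i\cap U_{i+1}\subset U_i^+,\qquad U_i\cap U_{i+1}^+=\emptyset,
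\end{equation}
and the cube $[-2r,2r]^3$ is disjoint from $U_1^+,U_2,\dots,U_n$.

Given $\eta_r=\zeta$, we have $\eta=\LE(\zeta\oplus R)$, where $R$ is a walk conditioned never to return to $\zeta$. Consider first an unconditioned walk $R$ which has left $B(3r/2)$ without returning to $\zeta$. We require it to do the following.
\begin{itemize}
\item It reaches $B(v_0,\ell/20)$ within $[-2r,2r]^3\setminus\oB(r)$.
\item For $i=1,\dots,n$ in turn, it realizes the event of Lemma \ref{PIECE} in $U_i$, with $\pi$ the whole past including $\zeta$. This is allowed by \eqref{tubes}. Call the resulting path $\kappa_i$.
\item Afterwards it never visits $[-3r-\ell/10,3r+\ell/10]^3$.
\end{itemize}
These events have conditional probability at least $p=p(D)>0$, and they imply that $R$ never returns to $\zeta$. The initial requirement, leaving $B(3r/2)$ before returning, is at least as likely as never returning. So the whole event has probability at least $p$ for the conditioned walk.

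On this event, by \eqref{tubes}, no $\kappa_i$ with $i<n$ is hit after stage $i$. Hence $\kappa_i$ is an initial segment of $\eta$, and it lies in $B(8r)$. It follows that $\cp(\eta_{8r}\cap B(y,5\ell))\ge c\ell$ for every $y\in\Sigma$. By the last exit decomposition, a walk from $y\in\Sigma$ hits $\eta_{8r}$ before leaving $B(y,10\ell)$ with probability at least $c_1$, where $c_1>0$ does not depend on $D$.

A walk started within $11\ell$ of $\Sigma$ leaves $B(8r)$ before visiting $\Sigma$ with probability at most $\theta(D)$, where $\theta(D)\to0$ as $D\to\infty$. Thus $q=\max_{y\in\Sigma}P^y(S[0,T_{8r}]\cap\eta_{8r}=\emptyset)$ satisfies $q\le(1-c_1)(q+\theta(D))$, and so $q\le\theta(D)/c_1$. Every walk from $\oB(r)$ visits $\Sigma$ before leaving $B(8r)$. We therefore have an $\eps$-cage once $D$ is large.
\end{proof}

\section{Spanning forests and the bound $\alpha<1/2$}\label{sec:up}
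We state four propositions in Section \ref{sec:setup} and deduce the bound in Section \ref{sec:ded}. The propositions are proved in the remaining subsections.

\subsection{Setup and statements}\label{sec:setup}
Consider a finite connected network with a distinguished vertex $\partial$. Sample a spanning tree with probability proportional to the product of its conductances, and delete $\partial$ to obtain a forest. The \emph{wired forest} of a finite set $A\subset\Z^3$ is the case in which $\Z^3\setminus A$ is collapsed to $\partial$.

Let $\gamma^v$ be the branch from $v$ to $\partial$. By Wilson's algorithm \cite{Wil}, branches can be generated in any order by loop-erasing walks stopped at $\partial$ or at an earlier branch. We write $\ev{u;v;w}$ for the event that $u,v,w$ lie in three different components of the forest. The event $\ev{uy;v;w}$ requires in addition that $y$ lies in the component of $u$, and similar symbols are read in the same way.

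Fix a vertex $o\ne\partial$. For a real symmetric matrix $\sA$ indexed by the vertices other than $\partial$, define a random matrix $M^\sA$, indexed by the components not containing $o$, by
\[M^\sA_{\mathcal C,\mathcal C'}=\sum_{u\in\mathcal C,\,v\in\mathcal C'}\sA_{uv}.\]
Set
\[
L(\sA)=E\tr M^\sA,\quad Q(\sA,\sA')=E\big[\tr M^\sA\tr M^{\sA'}-\tr(M^\sA M^{\sA'})\big],\quad K(\sA,\sA')=L(\sA)L(\sA')-Q(\sA,\sA').
\]

\begin{prop}\label{PSD}
The bilinear form $K$ is positive semidefinite.
\end{prop}

Let $\se_{uv}$ denote the matrix units. Then $L(\se_{uu})=P\ev{o;u}$ and $Q(\se_{uu},\se_{vv})=P\ev{o;u;v}$, which is zero for $u=v$. The Cauchy--Schwarz inequality for $K$ therefore gives
\begin{equation}\label{BK}
P\ev{o;u;v}\le2\,P\ev{o;u}\,P\ev{o;v}.
\end{equation}
The other three propositions concern the wired forest of $B(N)$.

\begin{prop}\label{APRIORI}
\emph{(a)} For $1\le s\le N$, put $\pi_s(u)=((|u|\vee s)/N)^\alpha$. Then
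\[
P\big(\ev{0;u}\,\big|\,\gamma^0[0,T_s]\big)\le C\pi_s(u),\qquad P\big(\ev{0;u;v}\,\big|\,\gamma^0[0,T_s]\big)\le C\pi_s(u)\pi_s(v).
\]
\emph{(b)} For $C\le r\le N/2$ there is $z$ with $cr\le|z|\le r$ and $P\ev{0;z}\ge c(|z|/N)^\alpha$.

\noindent\emph{(c)} For infinitely many $N$ there are neighbors $a,b$ of $0$ with $P\ev{0;a;b}\ge c/N$.
\end{prop}

\begin{prop}\label{EXTWO}
Suppose $\alpha=1/2$. Let $|u|,|v|\le r$ with $r\geq1$, let $y,w,w'\in B(N/8)$, and let $4r\le s\le\min\{|y|,|w|,|w'|\}$. Then
\begin{align*}
\big|P\ev{uy;v}-P\ev{u;vy}\big|&\le C\sqrt{\frac{|y|}N}\,\Big[\frac rs+\Big(\frac s{|y|}\Big)^{3/2}\Big],\\
\big|P\ev{uy;v;ww'}-P\ev{u;vy;ww'}\big|&\le C\frac{\sqrt{|y||w|}}N\Big[\frac rs+\Big(\frac s{|y|}\Big)^{3/2}+\Big(\frac s{|w|}\Big)^{3/2}+\frac s{|w'|}1_{w'\ne w}\Big].
\end{align*}
\end{prop}

\begin{prop}\label{EXTHREE}
Suppose $\alpha=1/2$, and let $a$ be a neighbor of $0$. For every $\eps>0$, if $y\in B(N/8)$ and both $|z|$ and $|y|/|z|$ are large enough in terms of $\eps$, then
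\[
\big|P\ev{0;a;zy}-P\ev{0;ay;z}\big|\le\eps\,|z|^{1/2}/N.
\]
\end{prop}

\subsection{Proof that $\alpha<1/2$}\label{sec:ded}
Parts (a) and (c) of Proposition \ref{APRIORI} give $\alpha\le1/2$. Suppose that $\alpha=1/2$. Take $o=0$, and take $N,a,b$ as in part (c). By \eqref{BK} and part (a), both $P\ev{0;a}$ and $P\ev{0;b}$ are comparable to $N^{-1/2}$.

Put $\sV_u=\se_{uu}/P\ev{0;u}$ and $\sA_0=\sV_a+\sV_b$. Then $L(\sA_0)=2$, $Q(\sA_0,\sA_0)\ge c$ and $K(\sA_0,\sA_0)\le4$. Whenever $P\ev{0;z}>0$, the matrix $\sA_0-2\sV_z$ is in the kernel of $L$, so $Q$ is nonpositive on it. This means that
\begin{equation}\label{ref}
Q(\sA_0,\sV_z)\ge\tfrac14Q(\sA_0,\sA_0)\ge c.
\end{equation}

Fix $\eps\in(0,1)$, then an integer $\lambda\ge\eps^{-10}$ which is large in terms of $\eps$, and then an integer $J\ge\sqrt\lambda/\eps$. The constants $c,C$ below do not depend on these choices. If $N$ is large, Proposition \ref{APRIORI}(b) provides points $z_1,\dots,z_J$ whose norms $r_j=|z_j|$ satisfy
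\[
r_1\ge\lambda^6,\qquad r_{j+1}\ge\lambda^2r_j,\qquad N\ge\lambda^2r_J,\qquad P\ev{0;z_j}\ge c\,(r_j/N)^{1/2}.
\]
Let $y_j=\lambda z_j$, and define
\[
\sD_j=(N/r_j)^{1/2}\big(\se_{z_jz_j}-\se_{z_jy_j}-\se_{y_jz_j}\big).
\]
Apart from the prefactor, $M^{\sD_j}$ has the following entries. On $\ev{0;z_j}$ it has one diagonal entry, at the component of $z_j$. This entry is $-1$ if that component contains $y_j$, and $+1$ otherwise. On $\ev{0;z_j;y_j}$ it also has two off-diagonal entries equal to $-1$. All other entries vanish. Note that $P\ev{0;z_j;y_j}\le C\sqrt\lambda\,r_j/N$.

\medskip\noindent\emph{Step 1: the mean and the norm.} We drop the index $j$. Then
\[
L(\sD)=(N/r)^{1/2}\big(P\ev{0y;z}-P\ev{0;zy}+P\ev{0;z;y}\big).
\]
Proposition \ref{EXTWO} with $s=\lambda^{3/5}r$ gives $|L(\sD)|\le C\lambda^{-1/10}\le C\eps$. Since $Q(\sD,\sD)=-2(N/r)P\ev{0;z;y}$, we get $K(\sD,\sD)\le C\sqrt\lambda$.

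\medskip\noindent\emph{Step 2: almost orthogonality.} Let $i<j$, and write $z,y,z',y'$ for $z_i,y_i,z_j,y_j$. Separating the event $\ev{0;z;y}$, we find
\begin{align*}
\frac{\sqrt{r_ir_j}}N\,Q(\sD_i,\sD_j)={}&\big(P\ev{0y;z;z'}-P\ev{0;zy;z'}\big)\\
&-2\big(P\ev{0y;z;z'y'}-P\ev{0;zy;z'y'}\big)+O\big(P\ev{0;z;y}\big).
\end{align*}
Apply Proposition \ref{EXTWO} with $s=\lambda^{3/5}r_i$, $w=z'$ and $w'\in\{z',y'\}$. This gives $|Q(\sD_i,\sD_j)|\le C\eps$, and hence $|K(\sD_i,\sD_j)|\le C\eps$.

\medskip\noindent\emph{Step 3: correlation with $\sA_0$.} We drop the index again. The events $\ev{0y;a;z}$, $\ev{0;ay;z}$ and $\ev{0;a;zy}$ are disjoint subsets of $\ev{0;a;z}$. Apply Proposition \ref{EXTWO} to $u=0$, $v=a$, $w=w'=z$ and $s=r^{3/5}$, with $1$ in place of the radius $r$ there. It shows that the first two probabilities differ by at most $C\sqrt\lambda\,r^{2/5}/N\le C\eps\sqrt r/N$. Proposition \ref{EXTHREE} gives the same bound for the last two. Therefore
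\[
(r/N)^{1/2}Q(\se_{aa},\sD)=P\ev{0;a;z}-2P\ev{0;a;zy}\ge\tfrac13P\ev{0;a;z}-C\eps\sqrt r/N.
\]
The same holds for $b$. By \eqref{ref},
\[
Q(\sA_0,\sD)\ge\tfrac13(N/r)^{1/2}P\ev{0;z}\,Q(\sA_0,\sV_z)-C\eps\ge c-C\eps.
\]
With Step 1, this gives $-K(\sA_0,\sD)\ge c-C\eps$.

\medskip
Now let $\overline\sD=J^{-1}\sum_j\sD_j$. Steps 1 and 2 give $K(\overline\sD,\overline\sD)\le C\sqrt\lambda/J+C\eps\le C\eps$. By Step 3 and Cauchy--Schwarz,
\[
c-C\eps\le|K(\sA_0,\overline\sD)|\le C\sqrt\eps .
\]
This is false for small $\eps$, so $\alpha<1/2$.\qed

\subsection{Proof of Proposition \ref{PSD}}
Call a complex polynomial \emph{stable} if it is identically zero, or has no zero with all variables in the open right half-plane. Stability is preserved by differentiating in a variable and by setting a variable to $0$; these are the usual consequences of the Gauss--Lucas and Hurwitz theorems.

We need the following case of the Lieb--Sokal lemma \cite{LiSo}. Suppose that $p_{00}+p_{10}\xi+p_{01}\xi'+p_{11}\xi\xi'$ is stable, where the $p_{ij}$ are polynomials in other variables. Then $p_{00}+p_{11}$ is stable. Indeed, substitute $\xi'=1/\xi$, multiply by $\xi$, differentiate in $\xi$, and set $\xi=0$.

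Split $\partial$ into leaves, one for each edge incident to it. On the vertex set of the split graph, let $b_e$ be the signed incidence vector of the edge $e$, let $\Pi$ be the coordinate projection onto the new leaves, and extend $\sA$ by zero. Put
\[
\mathsf Z=s\Pi+t\,\se_{oo}+i\sA,\qquad f(\xi,s,t)=\det\Big(\mathsf Z+\sum_e\xi_e\,b_eb_e^T\Big).
\]
If all variables have positive real part, the Hermitian part of this matrix is positive definite. So $f$ is stable. By the matrix-tree theorem, the same reasoning shows that the polynomial $\sum_T\prod_{e\in T}c_e\xi'_e$ is stable, where $T$ runs over the spanning trees of the original network and $c_e$ are its conductances.

Both polynomials have degree at most one in each edge variable. Multiply them, and apply the lemma to every pair $(\xi_e,\xi'_e)$. We conclude that $E[f_T]$ is stable in $(s,t)$, where $T$ is the random tree and $f_T$ is the coefficient of $\prod_{e\in T}\xi_e$ in $f$.

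In the split graph, $T$ is a forest with exactly one new leaf in each component. Extracting the coefficient of $\xi_e$ merges the two endpoints of $e$, by adding their rows and adding their columns. So $f_T=\det(\mathsf N^T\mathsf Z\mathsf N)$, where the columns of $\mathsf N$ are the indicators of the components. Here $\mathsf N^T\Pi\mathsf N=I$. Differentiating in $t$ removes the component of $o$. Hence the monic polynomial
\[
E\det(sI+iM^\sA)
\]
has no zero with $\operatorname{Re}s>0$. In this formula $M^\sA$ is padded with zeros to size $\deg(\partial)-1$.

The same holds for $-\sA$, so all zeros are purely imaginary. Thus $E\det(sI+M^\sA)=\prod_k(s+\mu_k)$ with real $\mu_k$. Comparing coefficients gives $\sum_k\mu_k=L(\sA)$ and $2\sum_{k<l}\mu_k\mu_l=Q(\sA,\sA)$. Therefore $K(\sA,\sA)=\sum_k\mu_k^2\ge0$.\qed

\subsection{Proof of Proposition \ref{APRIORI}}
Write $\gamma=\gamma^0$ and $h_V(u)=P^u(S[0,T_N)\cap V=\emptyset)$. This function is subharmonic in $B(N)$, and $P(\ev{0;u}|\gamma)=h_\gamma(u)$. Each exit vertex has harmonic measure $O(N^{-2})$ from $0$, so (F3) gives
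\begin{equation}\label{hEs}
E\,h_{\gamma^{(t)}}(0)\asymp(t/N)^\alpha.
\end{equation}

\noindent(a) We may assume $t:=4(|u|\vee s)\le N$. By Harnack's inequality, $h_\gamma(u)\le h_{\gamma^{(t)}}(u)\le Ch_{\gamma^{(t)}}(0)$. The first bound now follows from (F2) and \eqref{hEs}.

For the second bound, condition on $\gamma[0,T_s]=\zeta$, with endpoint $o$. We may assume $o\in B(N)$. Let $\varphi=h_{\zeta\setminus\{o\}}$, which equals $1$ outside $B(N)$. The walk conditioned to avoid $\zeta\setminus\{o\}$ is the network walk with conductances $\varphi(x)\varphi(x')$ on $\{\varphi>0\}$. Let $P_\varphi$ be the law of the wired forest of this network. The domain Markov property and Wilson's algorithm give
\[
P(\ev{0;u}\,|\,\zeta)=\varphi(u)P_\varphi\ev{o;u},\qquad P(\ev{0;u;v}\,|\,\zeta)=\varphi(u)\varphi(v)P_\varphi\ev{o;u;v}.
\]
It remains to apply \eqref{BK} to $P_\varphi$.

\medskip\noindent(b) Let $D$ be a large constant and $t=r/(3D^2)$. Let $\mathcal B$ be the event that $\gamma$ leaves $B(Dt)$ before its last visit to $\partial B(t)$.

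Given $\gamma^{(Dt)}$, the reversal of the rest of $\gamma$ is the loop-erasure of a walk conditioned to hit $0$ before returning to $\gamma^{(Dt)}$ or leaving $B(N)$. The probability of this conditioning event is at least $c/t$ from $\partial B(t)$, and at most $C/(Dt)$ from outside $B(Dt)$. Hence $P(\mathcal B\,|\,\gamma^{(Dt)})\le C/D$, and
\[
E[h_{\gamma^{(t)}}(0);\mathcal B]\le(C/D)\,E\,h_{\gamma^{(Dt)}}(0)\le CD^{\alpha-1}(t/N)^\alpha.
\]
As $\alpha<1$, this is at most half of $E\,h_{\gamma^{(t)}}(0)$ when $D$ is large.

Off $\mathcal B$ we have $\gamma\subset\gamma^{(t)}\cup B(Dt)$. The maximum of $h_{\gamma^{(t)}}$ on $\oB(D^2t)$ is attained at some $x\in\partial B(D^2t)$. A walk from $x$ hits $B(Dt)$ with probability at most $1/2$. Therefore
\[
\tfrac12h_{\gamma^{(t)}}(0)\le\tfrac12h_{\gamma^{(t)}}(x)\le h_\gamma(x)\le C\avg_{B(r)}h_\gamma .
\]
Taking expectations yields $z\in B(r)$ with $P\ev{0;z}\ge c(r/N)^\alpha$. Part (a) forces $|z|\ge cr$.

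\medskip\noindent(c) Let $q_N$ be the maximum of $P\ev{0;a;b}$ over neighbors $a,b$ of $0$, and suppose that $Nq_N\to0$. If $A'\subset A$, the wired forest of $A$ stochastically dominates that of $A'$ \cite{FM}. Consequently, for the wired forest of $\Lambda=[-n,n]^3\cap\Z^3$,
\begin{equation}\label{count}
\sum_{x\in\Lambda}\ \sum_{a,b\in\Lambda\text{ neighbors of }x}P_\Lambda\ev{x;a;b}\le Cn^2\Big(1+\sum_{2\le N\le n+1}q_N\Big)=o(n^2\log n).
\end{equation}

Take distinct $z,w$ on the bottom face, and a spanning tree in which their branches first meet at a vertex $x\in\Lambda\setminus\{z,w\}$. Delete the edges $ax$ and $bx$ by which the branches enter $x$, and add the downward boundary edges at $z$ and $w$. The new spanning tree lies in $\ev{x;a;b}$. Together with $x,a,b$, it determines $z$, $w$ and the old tree. The left side of \eqref{count} is therefore at least
\[
\sum_{z\ne w}\big(P_\Lambda(z,w\text{ lie in one component})-2G_\Lambda(z,w)\big).
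\]
Each visit to the bottom face is followed by killing with probability at least $1/6$, so the Green's function terms sum to $O(n^2)$.

By \cite[Lemma 1.2]{LPS}, for two independent transient or killed Markov chains with the same transition probabilities, one hits the loop-erasure of the other with at least $2^{-8}$ times the probability that they intersect. Let $z,w$ lie in the central quarter of the face. By gambler's ruin, each of their walks reaches a height of order $|z-w|$ nearby with probability at least $c/|z-w|$. The two walks then intersect within $\Lambda$ with probability at least $c$, by the second moment computation in Lemma \ref{PIECE}. So the displayed sum is at least $c\sum|z-w|^{-2}-Cn^2\ge c'n^2\log n$ for large $n$. This contradicts \eqref{count}.\qed

\subsection{Proof of Proposition \ref{EXTWO}}
We first record two tools, which are also used in the next subsection. Write
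\[(h_1\wedge h_2)(u,v)=h_1(u)h_2(v)-h_1(v)h_2(u).\]
Condition on some branches, and regard their vertices and the unused boundary edges as roots. Let $R_1,R_2$ be disjoint sets of roots, and let $h_i(u)$ be the probability that the first root met by a walk from $u$ lies in $R_i$. Write $u\to R_i$ if the first root on $\gamma^u$ lies in $R_i$. Fomin's identity \cite{Fom} states that, conditionally on the given branches,
\begin{equation}\label{fomin}
P(u\to R_1,\,v\to R_2)-P(v\to R_1,\,u\to R_2)=(h_1\wedge h_2)(u,v).
\end{equation}
Next, let $3s\le N$. Generate $\gamma^y$ after $\gamma^u$ and $\gamma^v$, stop its walk on entering $B(s)$, and apply the mean value inequality to $h_{\gamma^u\cup\gamma^v}$. This gives
\begin{equation}\label{deep}
P\big(\ev{u;v;y},\ \gamma^y\cap B(s)\ne\emptyset\ \big|\ \gamma^u,\gamma^v\big)\le C\frac s{|y|}\avg_{x\in B(3s)}P\big(\ev{u;v;x}\ \big|\ \gamma^u,\gamma^v\big).
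\end{equation}
The same holds with $v$ omitted.

We prove the second bound of the proposition. The first is obtained by omitting $w$ and $w'$ throughout. By Proposition \ref{APRIORI}(a), $P\ev{u;x}\le P\ev{0;u}+P\ev{0;x}\le C((|x|\vee r)/N)^{1/2}$. So \eqref{BK} gives
\begin{equation}\label{three}
P\ev{u;x;x'}\le C\sqrt{(|x|\vee r)(|x'|\vee r)}\,/N,
\end{equation}
and likewise with $v$ in place of $u$.

Condition on $\gamma^y,\gamma^w,\gamma^{w'}$, on the event $\ev{y;ww'}$. Let $R_1$ consist of the roots in the component of $y$, and $R_2$ of the roots in neither that component nor the one of $w$. By \eqref{fomin}, the difference to be bounded equals $E[(h_1\wedge h_2)(u,v);\ev{y;ww'}]$.

If the three branches avoid $B(s)$, then $h_1$ and $h_2$ are nonnegative and harmonic there. The Harnack and difference estimates give $|(h_1\wedge h_2)(u,v)|\le C(r/s)h_2(v)$. This case contributes at most $C(r/s)P\ev{v;y;w}$, which by \eqref{three} is the first term of the bound.

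Otherwise we use $|(h_1\wedge h_2)(u,v)|\le h_2(u)+h_2(v)$. The contribution of $h_2(u)$ is the probability that $\ev{u;y;ww'}$ holds and one of the three branches meets $B(s)$. For $\gamma^y$ and $\gamma^w$, \eqref{deep} and \eqref{three} give the second and third terms. If only $\gamma^{w'}$ meets $B(s)$, generate it last. It merges with $\gamma^w$, so its own walk must visit $B(s)$. The probability is at most $C(s/|w'|)P\ev{u;y;w}$, which is the last term. The contribution of $h_2(v)$ is bounded in the same way.\qed

\subsection{Proof of Proposition \ref{EXTHREE}}
Now the third branch passes through the ball in which we need an estimate, so we must allow an arbitrary obstacle. The next lemma uses a Gram determinant, a device familiar from dimension bounds for spaces of harmonic functions \cite{CM}. Let $\|f_1\wedge f_2\|_r$ be the maximum of $|f_1\wedge f_2|$ on $\oB(r)\times\oB(r)$.

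\begin{lem}\label{WEDGE}
Let $V\subset\Z^3$ be arbitrary. Suppose that $f_1,f_2:\oB(s)\to\mathbb R$ vanish on $V$ and are harmonic on $B(s)\setminus V$. Then $\|f_1\wedge f_2\|_r\le C(r/s)\|f_1\wedge f_2\|_s$ for $1\le r\le s$.
\end{lem}
\begin{proof}
We may assume that $s\ge40r$ and $\|f_1\wedge f_2\|_s>0$. Let $(u_1,u_2)$ attain this maximum, and change the basis of the span so that $f_i(u_j)=\delta_{ij}$. Then $\|f_1\wedge f_2\|_s=1$ and $|f_1|,|f_2|\le1$.

Let $\Delta f(x)$ and $|\nabla f|^2(x)$ be the averages of $f(y)-f(x)$ and $(f(y)-f(x))^2$ over the neighbors $y$ of $x$. Thus $\Delta f^2=|\nabla f|^2+2f\Delta f$. The semigroup $P_t=e^{t\Delta}$ commutes with translations, so for finitely supported $F$,
\begin{equation}\label{poinc}
P_tF^2-(P_tF)^2=\int_0^tP_\tau|\nabla P_{t-\tau}F|^2\,d\tau\le t\,P_t|\nabla F|^2.
\end{equation}

Let $f=\xi_1f_1+\xi_2f_2$ with $|\xi|=1$. Then $f\Delta f=0$ in $B(s)$. Hence $f^2$ is subharmonic there, and $\sum_xG_{B(s)}(0,x)|\nabla f|^2(x)\le2$. In particular $\sum_{B(s/2)}|\nabla f|^2\le Cs$.

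Put $F=\chi f$, where $\chi$ is a smooth cutoff on scale $s$, equal to $1$ on $B(s/4)$ and to $0$ off $B(s/2)$. Then $F\Delta F$ is supported in $B(s/2)\setminus B(s/5)$, and $|F\Delta F|\le C(s^{-2}+|\nabla f|^2)$. On this set the heat kernel from $0$ is at most $Cts^{-5}$. Thus
\[2t\,|P_t(F\Delta F)(0)|\le C_1t^2s^{-4}.\]

Define a symmetric $2\times2$ matrix $\Gamma(t)$ and a vector $\mu(t)$ by $\xi^T\Gamma\xi=P_tF^2(0)$ and $\xi\cdot\mu=P_tF(0)$. By \eqref{poinc}, $t\Gamma'\ge\Gamma-\mu\mu^T-C_1t^2s^{-4}I$ as quadratic forms. The positive definite matrix $H=\Gamma+C_1t^2s^{-4}I$ therefore satisfies $tH'\ge H-\mu\mu^T$ and $H\ge\mu\mu^T$. Consequently
\[
t\,(\log\det H)'=t\tr(H^{-1}H')\ge2-\mu^TH^{-1}\mu\ge1,
\]
and so $\det\Gamma(r^2)\le\det H(r^2)\le(r/s)^2\det H(s^2)\le C(r/s)^2$.

At time $r^2$ the heat kernel is at least $cr^{-3}$ on $B(3r)$. By the Cauchy--Binet formula, $\det\Gamma(r^2)\ge c\avg_{B(3r)^2}(f_1\wedge f_2)^2$. The function $(f_1\wedge f_2)^2$ is subharmonic in each variable, so two applications of the mean value inequality finish the proof.
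\end{proof}

\begin{proof}[Proof of Proposition \ref{EXTHREE}]
Let $r=|z|$ and fix $\theta\in(0,1)$. Condition on $\gamma^0$ and $\gamma^y$, on the event $\ev{0;y}$. Take $R_1=\gamma^y\cap B(N)$, and let $R_2$ be the set of unused boundary edges. By \eqref{fomin}, we must bound $E[(h_1\wedge h_2)(z,a);\ev{0;y}]$.

We split this expectation according to the dyadic number $s\in[1,|y|]$ with $s\le{\rm dist}(0,\gamma^y)<2s$. Put $\underline s=s\wedge r$ and $\bar s=s\vee r$. Both $h_i$ vanish on $\gamma^0\cap B(N)$ and are harmonic on $B(s)\setminus\gamma^0$. Running a walk from $a$ until it leaves $B(\underline s)$ gives
\[
|(h_1\wedge h_2)(z,a)|\le6X_{\underline s}(\gamma^0)\,\|h_1\wedge h_2\|_r.
\]
If $\gamma^0$ has a $\theta$-cage at a dyadic scale $t\in[r,s/8]$, then $\|h_1\wedge h_2\|_t\le\theta^2\|h_1\wedge h_2\|_{8t}$. Let $\psi_s=\theta^2$ if there is such a scale, and $\psi_s=1$ otherwise. When $s>r$, apply Lemma \ref{WEDGE}, on both sides of the cage if there is one. In all cases, as $0\le h_1\le1$ and $h_2$ is subharmonic in $B(N)$,
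\[
\|h_1\wedge h_2\|_r\le C\psi_s\frac r{\bar s}\max_{\oB(\bar s)}h_2\le C\psi_s\frac r{\bar s}\avg_{B(3\bar s)}h_2.
\]

The variable $X_{\underline s}(\gamma^0)\psi_s$ is determined by $\gamma^0[0,T_s]$. For $v\in B(3\bar s)$, \eqref{deep} and Proposition \ref{APRIORI}(a) give
\[
E\big[h_2(v);\ \ev{0;y},\ \gamma^y\cap B(2s)\ne\emptyset\ \big|\ \gamma^0[0,T_s]\big]\le C\frac s{|y|}\frac{\sqrt{s\bar s}}N.
\]
By (F1), Lemma \ref{MEAN} and Proposition \ref{CAGE}, for $r$ large in terms of $\theta$,
\[
E[X_{\underline s}(\gamma^0)\psi_s]\le C\underline s^{-1/2}\big(\theta^2+(1-p)^{n(s)}\big).
\]
Here $p=p(\theta)>0$, and $n(s)$ is the largest number of non-overlapping intervals $[t,8t]\subset[r,s]$ with $t$ dyadic.

Since $(r/\bar s)\,\underline s^{-1/2}\sqrt{s\bar s}=\sqrt r$, the total is at most
\[
C\frac{\sqrt r}N\sum_{s\le|y|\text{ dyadic}}\frac s{|y|}\big(\theta^2+(1-p)^{n(s)}\big).
\]
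The sum is at most $2\theta^2+o(1)$ as $|y|/r\to\infty$. Choosing $\theta$ small completes the proof.
\end{proof}

\section{One-point function estimates down to the lattice scale}\label{sec:unif}
\subsection{Outline of the proof}
Let $u_m(x)=P(x\in\gamma_m)$ and $d=\min\{|x|,m-|x|\}$. For a small constant $\theta\in(0,1/4)$, put
\[t=d^{-\theta},\qquad m'=\lceil t^{-8}d\,\rceil.\]

\begin{prop}\label{COMPARE}
Suppose that $d$ is large and $m\ge10m'$.

\noindent\emph{(a)} If $d=|x|$, then $u_m(x)=(1+O(t))\,u_{m'}(x)+O(td^{-1-\alpha})$.

\noindent\emph{(b)} If $d=m-|x|$, there is $x'\in\Z^3$ with $m'-|x'|=d+O(1)$ and $m^2u_m(x)=m'^2u_{m'}(x')+O(td^{1-\alpha})$.
\end{prop}

\begin{proof}[Proof of \eqref{new} assuming Proposition \ref{COMPARE}]
For bounded $d\geq1$, the claim follows from $u_m(x)\le G_{B(m)}(0,x)$ and \eqref{gasym}. So let $d$ be large. With $c,\delta$ as in \eqref{old}, choose $\theta$ so that $8c\theta\le\delta/2$. If $m<10m'$, the relative error in \eqref{old} is already $O(d^{-\delta/2})$.

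Otherwise, apply the proposition, and then \eqref{old} and \eqref{gasym} in $B(m')$. This gives $u_m(x)=b_1d^{-1-\alpha}$ in case (a) and $u_m(x)=b_2d^{1-\alpha}m^{-2}$ in case (b), up to a factor $1+O(d^{-\delta'})$ with $\delta'>0$. Since $d/m\le t^8$, \eqref{gasym} gives the same expansions for $g(x/m)m^{-1-\alpha}$.
\end{proof}

\subsection{Proof of Proposition \ref{COMPARE}(a)}
Let $\rho=d/t$. By (F1), the probabilities that $\gamma_m$ and $\gamma_{m'}$ visit $x$ before leaving $B(\rho)$ agree up to a factor $1+O(t)$. For either path, the probability of a later visit is at most $\sum W(\omega)X_{d/4}(\hat\omega_{d/4})$, where the sum is over paths from $0$ to $x$ which leave $B(\rho)$. By Lemmas \ref{DOM} and \ref{MEAN}, this is $O(d^{-\alpha}/\rho)$.\qed

\subsection{Proof of Proposition \ref{COMPARE}(b)}
Choose $a\in\Z^3$ within distance $1$ of $(m-m'-1)x/|x|$. Put $x'=x-a$, $A=B(m)$ and $A'=B(a,m')$. Then $A'\subset A$. Call $m-|y|$ the depth of $y$, and let
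\[
\phi=m^2G_A(\cdot,0),\qquad\phi'=m'^2G_{A'}(\cdot,a).
\]
Recall that $G_{B(m)}(y,0)=\frac3{2\pi}(|y|^{-1}-m^{-1})+O(|y|^{-2})$ in $B(m)\setminus\{0\}$. For $y\in\oB(x,d/t^2)$, Taylor expansion gives $m'-|y-a|=m-|y|+O(t^4d)$. Hence on this set
\begin{equation}\label{phi}
\phi(y),\ \phi'(y)=\tfrac3{2\pi}(m-|y|)_++O(t^4d).
\end{equation}

Let $r=d/16$, and let $T$ be the exit time of $S$ from $B(x,r)$. Run Wilson's algorithm in $A$ first from $x$, which gives a branch $\gamma$. Then run it from $0$, and reverse this second walk. We obtain
\[
m^2u_m(x)=E\,\Phi(\gamma),\qquad\Phi(\gamma)=E^x\big[\phi(S_T)-\phi(S_\tau);\,T<\tau\big],
\]
where $\tau$ is the first positive time at which $S$ is in $\gamma\cup A^c$. Define $\gamma',\tau',\Phi'$ in the same way for $A'$.

Let $\zeta$ be the initial part of the branch, up to its exit from $B(x,r)$. Let $z$ be its endpoint, and write $X(\zeta)=X_r(\zeta-x)$. Then $0\le\Phi,\Phi'\le Cd\,X(\zeta)$. With $R$ a simple random walk from $z$,
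\begin{equation}\label{decomp}
m^2u_m(x)=\sum_\zeta W_A(\zeta)\,E^z\Big[\Phi\big(\zeta\oplus\LE(R[0,\tau_A])\big);\ R[1,\tau_A]\cap\zeta=\emptyset\Big].
\end{equation}
The analogous formula holds for $m'^2u_{m'}(x')$. We use the same $R$ in both, and show that corresponding summands differ by $O(td)\,W(\zeta)\Esc(\zeta,z)X(\zeta)$. The sum of these errors is $O(td)E[X_r]=O(td^{1-\alpha})$, as required.

Call $R$ good if the following three conditions hold.
\begin{itemize}
\item $R[0,\tau_A]\subset B(x,d/t)$.
\item All points of $R[\tau_{A'},\tau_A]$ have depth at most $t^3d$.
\item If $\sigma$ is the first time at depth at most $t^3d$, then $R[\sigma,\tau_A]\subset B(R_\sigma,t^2d)$.
\end{itemize}
A walk at depth $h$ travels distance $\ell$ before leaving $A$ with probability at most $C(h+1)/\ell$. So each condition fails with probability $O(t)$, from any starting point in $\oB(x,2r)$. By \eqref{exit}, the walks which are not good contribute an admissible error.

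\medskip\noindent\emph{Step 1: $W_A(\zeta)=(1+O(t))W_{A'}(\zeta)$.} The $j$-th Green's function in $W_A(\zeta)$ is $(1-f_j)^{-1}$, where $f_j\le1-c$ is a return probability. Define $f'_j$ likewise for $A'$. The difference $f_j-f'_j$ is the probability that a walk from $\zeta_j$ leaves $A'$ but not $A$, and then makes its first return to $\zeta[0,j]$ at $\zeta_j$.

Put $e_j=\Esc(\zeta[0,j],\zeta_j)$. Leaving $B(x,2r)$ costs a factor $Ce_j$ by \eqref{exit}. Leaving $A'$ and coming back to $B(x,8r)$ within $A$ costs $O(t)$. The final return costs $Ce_j/r$, by reversal and \eqref{exit}. Lemma \ref{CAP} now gives
\[\sum_j(f_j-f'_j)\le Ct\,\cp(\zeta)/r\le Ct.\]

\noindent\emph{Step 2: good walks.} If $R$ is good, the avoidance events in the two versions of \eqref{decomp} coincide. On them, $\gamma$ and $\gamma'$ agree until they first reach depth $t^3d$, and their remaining parts lie in $B^*=B(R_\sigma,t^2d)$. In particular $\{T<\tau\}=\{T<\tau'\}$, and this event has probability at most $X(\zeta)$. In view of \eqref{phi} and \eqref{exit}, it remains to show that
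\[
E^y\phi(S_\tau)-E^y\phi'(S_{\tau'})=O(td)\qquad\text{for }y\in\partial B(x,r)\setminus\gamma.
\]

Both random variables lie in $[0,Cd/t]$. The walk $S$ hits $B^*$ with probability $O(t^2)$, and it leaves $B(x,d/t^2)$ before leaving $A'$ with probability $O(t^2)$. These two events contribute $O(td)$.

Outside them there are two cases. If $S$ hits $\gamma\cap\gamma'$ before leaving $A'$, then $\tau=\tau'$, and the difference is $O(t^4d)$ by \eqref{phi}. Otherwise $\tau'=\tau_{A'}\le\tau$, so $\phi'(S_{\tau'})=0$ and $\phi(S_{\tau'})=O(t^4d)$. Since $\phi$ is nonnegative and superharmonic in $A$, the contribution of $\phi(S_\tau)$ in this case is also $O(t^4d)$.

This proves Proposition \ref{COMPARE}, and completes the proof of Theorem \ref{MAIN}.\qed

\end{document}
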